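\documentclass[12pt,a4paper]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,stmaryrd,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\fA}{\mathfrak{A}}
\newcommand{\fB}{\mathfrak{B}}
\newcommand{\cg}{\mathfrak{g}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\sd}{\mathsf{d}}
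\newcommand{\ii}{\mathrm{i}}
\newcommand{\np}{\mathsf{np}}
\newcommand{\Kr}{\mathsf{Kr}}
\newcommand{\set}[1]{\llbracket #1\rrbracket}
\DeclareMathOperator*{\res}{res}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dist}{dist}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Uniqueness and summability of non-perturbative differentials]{Uniqueness and Borel summability of KP integrable non-perturbative differentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the non-perturbative differentials of topological recursion are the only KP integrable solutions of the loop equations. We then show that their integrability holds beyond formal series. On an algebraic spectral curve of any genus, degree and ramification, with $dy$ regular and non-zero at the key points, their tau function is Borel summable in $\hbar$ in almost every direction, and the sum is a KP tau function.
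\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Krichever's construction \cite{Kri} attaches solutions of the KP hierarchy to a compact Riemann surface. Borot and Eynard \cite{BE} proposed that, once the surface carries two functions $x$ and $y$, these solutions are the leading terms of series in $\hbar$ obtained by coupling $\Theta$ functions to topological recursion as in \cite{EM}. They conjectured that the series are KP integrable, and hoped that they describe the asymptotics of actual solutions. The conjecture was proved by Alexandrov, Bychkov, Dunin-Barkowski, Kazarian, and Shadrin \cite{NP}, who later extended the result to blobbed topological recursion with KP integrable blobs \cite{Blob}.

Both theorems give sufficient conditions for integrability, and both concern formal power series, which in general diverge. We strengthen the theorem of \cite{NP} in these two respects. We prove its converse for all initial data. For algebraic spectral curves we also prove that the series can be summed to KP tau functions in which $\hbar$ is a number.

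\subsection{Notation}
\begin{itemize}
\item $\Sigma$ is a compact connected Riemann surface of genus $\cg$ with fixed $\fA$ and $\fB$ cycles. Its normalized holomorphic differentials, period matrix, Bergman kernel and prime form are $\eta$, $\cT$, $B$ and $E$. Sums over $1,\dots,\cg$ are suppressed.
\item $\set n=\{1,\dots,n\}$ and $z_J=(z_i)_{i\in J}$. The connected determinant $\det^\circ$ is the part of the determinant that comes from cycles of maximal length.
\item $C$ and $c$ are positive constants that may change from line to line. Exponentially small means $O(e^{-c/|\hbar|})$.
\end{itemize}

\subsection{KP integrable systems of differentials}\label{sec:KP}
Fix a finite set $\cP\subset\Sigma$. By a \emph{system} we mean a sequence of symmetric $n$-differentials $\omega_n$, $n\ge1$, which are formal power series in $\hbar$, such that each coefficient of $\omega_n-\delta_{n,2}B$ is meromorphic with poles only where an argument lies in $\cP$. Define, as expansions near $z^+=z^-$,
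\begin{align}
K(z^+,z^-)&=\frac1{E(z^+,z^-)}\exp\sum_{m\ge1}\frac1{m!}\Bigl(\int_{z^-}^{z^+}\Bigr)^m(\omega_m-\delta_{m,2}B),\label{eq:K}\\
\Omega(z^+,z^-;z_{\set n})&=K(z^+,z^-)\sum_{\substack{\set n=\sqcup_\alpha J_\alpha\\ J_\alpha\neq\emptyset}}\prod_\alpha\sum_{m\ge1}\frac1{m!}\Bigl(\int_{z^-}^{z^+}\Bigr)^m\omega_{m+|J_\alpha|}(\,\cdot\,,z_{J_\alpha}).
\end{align}

\begin{definition}
A system is \emph{KP integrable} if
\begin{equation}\label{eq:det}
\omega_n(z_{\set n})={\det}^\circ\|K(z_i,z_j)\|,\qquad n\ge2.
\end{equation}
\end{definition}

We use three standard facts; see \cite{XY} and \cite[Section 2]{Blob}.
\begin{itemize}
\item Let $z$ be a local coordinate at $o\notin\cP$. Define $\tau_{o,z}(t_1,t_2,\dots)$, with constant term $1$, by requiring $\partial_{t_{k_1}}\cdots\partial_{t_{k_n}}\log\tau_{o,z}|_{t=0}$ to be the coefficient of $\prod z_i^{k_i-1}dz_i$ in $\omega_n-\delta_{n,2}\frac{dz_1dz_2}{(z_1-z_2)^2}$. The system is KP integrable if and only if $\tau_{o,z}$ is a KP tau function.
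\item A KP integrable system satisfies
\begin{equation}\label{eq:chain}
\Omega(z^+,z^-;z_{\set n})=(-1)^n\sum_{\sigma\in\mathfrak S_n}K(z^+,z_{\sigma(1)})K(z_{\sigma(1)},z_{\sigma(2)})\cdots K(z_{\sigma(n)},z^-).
\end{equation}
\item Any kernel $K=\bigl(\frac1{z_1-z_2}+\text{regular}\bigr)\sqrt{dz_1}\sqrt{dz_2}$ defines KP integrable differentials by \eqref{eq:det}, with $\omega_1$ its regular part on the diagonal. The only pole on the diagonals is the standard pole of $\omega_2$, and \eqref{eq:K} recovers $K$.
\end{itemize}

\subsection{Topological recursion and loop equations}
The initial data of generalized topological recursion \cite{Gen} are $(\Sigma,dx,dy,\cP)$, where $dx$ and $dy$ are non-zero meromorphic differentials. The points of $\cP$ are called \emph{key points}. At each of them the orders of $dx$ and $dy$ must have sum at least $-1$ and must not both vanish. Put
\begin{equation}
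\cW_n(z,u;z_{\set n})=e^{-uy(z)+\frac1\hbar\int_{z^-}^{z^+}y\,dx}\,\Omega(z^+,z^-;z_{\set n}),\qquad x(z^\pm)=x(z)\pm\tfrac{u\hbar}2 .
\end{equation}

\begin{definition}
A system satisfies the \emph{loop equations} if, for all $n\ge0$ and $q\in\cP$,
\begin{equation}\label{eq:loop}
\sum_{r\ge0}\Bigl(-d\frac1{dy}\Bigr)^r[u^r]\,\cW_n(z,u;z_{\set n})\quad\text{is holomorphic at }z=q.
\end{equation}
\end{definition}

Topological recursion produces the solution with vanishing $\fA$-periods. We write it as $\omega_n^{\mathsf{tr}}+\delta_{n,2}B$, where $\omega^{\mathsf{tr}}_n=\sum_{2g-2+n>0}\hbar^{2g-2+n}\omega_n^{(g)}$. These differentials have no residues.

\subsection{Borel summation}
Let $\DD_{\theta,R}=\{\hbar:\Re(e^{\ii\theta}/\hbar)>R\}$. For $R>0$ this is a disc with $0$ on its boundary.

\begin{definition}\label{def:Borel}
A series $\hat f=\sum f_k\hbar^k$ is \emph{Borel summable in direction $\theta$} on $\DD_{\theta,R}$ if $\cB\hat f(\xi)=\sum f_k\xi^k/k!$ converges near $0$, continues analytically along $e^{\ii\theta}\R_{\ge0}$, and
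\[
s_\theta\hat f=\frac1\hbar\int_0^{e^{\ii\theta}\infty}e^{-\xi/\hbar}\,\cB\hat f(\xi)\,d\xi
\]
converges absolutely on $\DD_{\theta,R}$.
\end{definition}

We do not ask for continuation to a half-strip of fixed width. The singularities of $\cB\hat f$ are expected at integrals of $y\,dx$, and these may come arbitrarily close to the ray.

For general spectral curves with simple ramification, Borot, Eynard, and Giacchetto \cite{BEG} proved that the Borel transforms of the perturbative differentials converge near $0$. Summability is known in special cases. These include the free energies of curves of hypergeometric type \cite{IK} and the correlators of the degree two curves attached to the six Painlev\'e equations \cite{Pain}; see also \cite{AMNO}. For conjectures in genus one see \cite[Appendix C]{IILZ}. We know of no earlier summability theorem for general spectral curves, even in genus zero.

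\subsection{Results and methods}
The results are stated in Section~\ref{sec:main}.
\begin{itemize}
\item For any initial data, the KP integrable solutions of the loop equations are exactly the non-perturbative differentials (Theorem~\ref{thm:A}). No other function can replace $\Theta$ in their definition (Corollary~\ref{cor:theta}).
\item If $x$ and $y$ are meromorphic functions and $dy$ is regular and non-zero on $\cP$, the non-perturbative differentials and their tau functions are Borel summable in almost every direction, and the sums are KP integrable (Theorem~\ref{thm:B}).
\item In particular, the ordinary differentials of topological recursion on such a curve of genus zero are Borel summable in almost every direction (Corollary~\ref{cor:zero}).
\end{itemize}

The first theorem combines \cite{NP} with the classical description of Krichever's solutions in the Sato Grassmannian \cite{SW}. For the second we use a Riemann--Hilbert problem, with a global parametrix built from the Szeg\H o kernel as in \cite{Kor} and local parametrices as in \cite{DKMVZ}. We derive the loop equations from a linear differential equation following the idea of \cite{BeE}. The contour is a spectral network \cite{BNR,GMN}, grown order by order like a scattering diagram \cite{KS}. Relations between such networks, free fermions and tau functions were developed in \cite{CLT,HN}. Existence theorems for networks, with finiteness below a given mass, are in \cite{Kuw,CN}.

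When $\deg x\ge3$ the network can be infinite, and we add three steps to handle it. They are an exponential bound for its size (Proposition~\ref{prop:count}), an estimate that is uniform in the mass cutoff (Proposition~\ref{prop:bound}), and a countability argument that makes it unnecessary to follow the network as $\theta$ varies (Proposition~\ref{prop:compare}).

\section{Necessary facts about Szeg\H o kernels and Cauchy integrals}

\subsection{Szeg\H o kernels}\label{sec:Szego}
We refer to \cite{Fay}. For $w,\mu\in\C^\cg$ put $\Theta_\mu(w)=\sum_{k\in\Z^\cg+\mu}e^{\pi\ii k\cT k+2\pi\ii kw}$. If $\Theta_\mu(w)\ne0$, the Szeg\H o kernel is
\[
S(z_1,z_2)=\frac{\Theta_\mu\bigl(w+\int_{z_2}^{z_1}\eta\bigr)}{E(z_1,z_2)\,\Theta_\mu(w)}.
\]
In $z_1$ it is a meromorphic section of $L=K_\Sigma^{1/2}\otimes\mathcal N$, and in $z_2$ of $K_\Sigma\otimes L^{-1}$. Here $K_\Sigma^{1/2}$ is a fixed spin bundle, and $\mathcal N$ is the flat line bundle with multipliers
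\begin{equation}\label{eq:mult}
e^{2\pi\ii\mu_j}\ \text{ along }\fA_j,\qquad e^{-2\pi\ii w_j}\ \text{ along }\fB_j.
\end{equation}
One has $H^0(L)=H^1(L)=0$, and every line bundle with this property arises in this way. By Fay's identity, $S$ is the kernel of the KP integrable system of Krichever differentials
\[
\omega_n^\Kr(w,\mu)=\prod_{i=1}^n\bigl(\eta(z_i)\partial_w\bigr)\log\Theta_\mu(w)+\delta_{n,2}B .
\]
Changing $\mu$ with $w+\cT\mu$ fixed adds an arbitrary holomorphic differential to $\omega_1^\Kr$ and leaves the others unchanged.

\subsection{Cauchy integrals}\label{sec:Cauchy}
Let $\Gamma\subset\C$ be a finite union of compact analytic arcs, viewed as a graph with oriented edges. Let $\cC$ be the Cauchy integral over $\Gamma$, and $\cC_\pm$ its left and right boundary values. We call $\Gamma$ \emph{$C$-regular} if its length in any disc of radius $\epsilon$ is at most $C\epsilon$. By David's theorem \cite{Dav}, $\cC_\pm$ are bounded on $L^2(\Gamma)$, and for a $C$-regular curve the bound depends only on $C$. The same holds for a union of two such curves, since they can be joined by a segment.

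Let $\mathsf J$ be a bounded matrix function on $\Gamma$. A \emph{kernel for the jump $\mathsf J$} is a matrix $k(p,p')$ such that $k(p,p')-\frac1{p-p'}$ is, as a function of $p$, the Cauchy integral of an $L^2$ density, and $k_+=\mathsf Jk_-$. We regard $k$ as a half-differential in each variable, so that $\infty$ is an ordinary point.

If $\Gamma$ is fixed and $\|\mathsf J-1\|_\infty$ is small, the Neumann series gives a unique kernel. It equals $Y(p)Y(p')^{-1}/(p-p')$, where $Y_+=\mathsf JY_-$ and $Y(\infty)=1$. Its Taylor coefficients off $\Gamma$ are Lipschitz functions of $\mathsf J\in L^\infty$. We call this the \emph{small norm estimate}.

Suppose that $\mathsf g$ is holomorphic and invertible up to the boundary of each face of $\Gamma$, and equals $1$ near $\infty$ and near $p'$. Then $\mathsf gk$ is a kernel for $\mathsf g_+\mathsf J\mathsf g_-^{-1}$. Indeed, multiplication by $\mathsf g$ preserves Cauchy integrals. This follows from Cauchy's formula for smooth densities supported away from the vertices, and by continuity for all densities.

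\subsection{Two further tools}
The real field with the exponential and the restricted analytic functions is o-minimal \cite{DM}. The word \emph{definable} refers to this structure. In a definable family of sets the number of connected components, and hence of isolated points, is uniformly bounded. A definable function with countably many values has finitely many values.

We also use the Ramis--Sibuya theorem \cite{LR}. Suppose that bounded holomorphic functions on finitely many sectors covering a punctured neighbourhood of $0$ have exponentially small differences. Then they have a common Gevrey-1 asymptotic expansion $\hat f$. In particular $\cB\hat f$ converges near $0$, and on a ray in its sector each function differs from the truncated Laplace integral of $\cB\hat f$ by an exponentially small term.

\section{Basic constructions and main statements}\label{sec:main}

All proofs are given in Section~\ref{sec:proofs}.

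\subsection{Non-perturbative differentials}
For a 1-chain $\gamma$ in $\Sigma\setminus\cP$ put
\begin{align}
\cZ(\gamma)&=\exp\Bigl(\sum_{m\ge1}\frac1{m!}\Bigl(\int_\gamma+\frac1{2\pi\ii}\oint_\fB\partial_v\Bigr)^m\omega_m^{\mathsf{tr}}\Bigr)\Theta_\mu(w+v)\Big|_{v=\int_\gamma\eta}\label{eq:Z}\\
&=\sum_{k\in\Z^\cg+\mu}\exp\Bigl(\pi\ii k\cT k+2\pi\ii k\Bigl(w+\int_\gamma\eta\Bigr)+\sum_{m\ge1}\frac1{m!}\Bigl(\int_{\gamma+k\fB}\Bigr)^m\omega_m^{\mathsf{tr}}\Bigr).\notag
\end{align}
The \emph{non-perturbative differentials} $\omega_n^\np(w,\mu)$ are defined by
\[
\log\frac{\cZ(\gamma)}{\cZ(0)}=\sum_{m\ge1}\frac1{m!}\Bigl(\int_\gamma\Bigr)^m(\omega_m^\np-\delta_{m,2}B).
\]
They equal $\omega_n^\Kr(w,\mu)+O(\hbar)$, and their kernel is $K^\np(z_1,z_2)=\cZ([z_2,z_1])/(E(z_1,z_2)\cZ(0))$. Adding $\fA_j$ to $\gamma$ multiplies $\cZ$ by $e^{2\pi\ii\mu_j}$. Adding $\fB_j$ multiplies it by the usual factor for $\Theta$, as one sees by shifting $k$. Hence \emph{$K^\np$ has the multipliers \eqref{eq:mult} to all orders in $\hbar$}.

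\begin{theorem}[{\cite[Theorems 3.7 and 3.14, Remark 3.8, Corollary 3.15]{NP}}]\label{thm:source}
The system $\{\omega_n^\np(w,\mu)\}$ satisfies the loop equations and is KP integrable.
\end{theorem}

All coefficients are holomorphic in $(w,\mu)$. So we may substitute power series in $\hbar$ for $w$ and $\mu$, provided that $\Theta_\mu(w)\neq0$ at $\hbar=0$, and the theorem remains true.

\subsection{Classification of the integrable solutions}
Here the initial data are arbitrary.

\begin{theorem}\label{thm:A}
A solution of the loop equations is KP integrable if and only if it equals $\{\omega_n^\np(w,\mu)\}$ for some $w,\mu\in\C[[\hbar]]^\cg$ with $\Theta_\mu(w)|_{\hbar=0}\ne0$. The series $w$ and $\mu$ are unique modulo $\Z^\cg$.
\end{theorem}

Thus a KP integrable solution is determined by the monodromy of its kernel. For $\cg=0$ there is exactly one, the solution given by topological recursion.

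\begin{corollary}\label{cor:theta}
Replace $\Theta_\mu(w+v)$ in \eqref{eq:Z} by an invertible series $\Xi\in\C[[v,\hbar]]$. The resulting system is KP integrable if and only if $\Xi=a\,\Theta_\mu(w+v)$ for some power series $a,w,\mu$ in $\hbar$.
\end{corollary}

\subsection{KP integrability of the Borel sums}
Now let $x$ and $y$ be meromorphic functions, and let $\sd=\deg x$. Let $\Sigma_2$ be the normalization of the fibre product $\{(i,j)\in\Sigma^2:x(i)=x(j)\}$. It carries the differential $\varpi=(y(i)-y(j))\,dx$, which vanishes identically on some components. Let $\Delta\subset\PP^1$ be the finite set formed by $\infty$, the critical values of $x$, the images of the poles of $y$, and the images of the isolated zeros of $\varpi$.

\begin{theorem}\label{thm:B}
Assume that $dy$ is regular and non-zero at each key point. Fix $w,\mu\in\C^\cg$ with $\Theta_\mu(w)\neq0$, and a finite set $O\subset\Sigma\setminus\cP$ with local coordinates. For almost every $\theta$ the following holds.
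\begin{enumerate}
\item All Taylor coefficients of $K^\np-S$ at points of $O^2$ and of $\omega_n^\np-\delta_{n,2}B$ at points of $O^n$ are Borel summable in direction $\theta$. So are all coefficients of $\tau^\np_{o,z}$, $o\in O$. Summation preserves every polynomial relation among these series, in particular the determinantal identities and the Hirota equations.
\item Let $o\in O$ and $x(o)\notin\Delta$. Then all coefficients of $\tau^\np_{o,z}$ are summable on one disc $\DD_{\theta,R}$. For every $\hbar$ in this disc, $s_\theta\tau^\np_{o,z}$ is a KP tau function whose kernel converges near $(o,o)$. This kernel is a diagonal entry of
\begin{equation}\label{eq:Lax}
e^{-\frac1\hbar\int_{z_2}^{z_1}y\,dx}\;\Psi(x_1)\Psi(x_2)^{-1}\,\frac{\sqrt{dx_1}\sqrt{dx_2}}{x_1-x_2},\qquad\hbar\,\partial_x\Psi=\Psi\,\mathsf L(x,\hbar),
\end{equation}
where $x_i=x(z_i)$ and $\mathsf L$ is a $\sd\times\sd$ matrix, holomorphic in $\hbar$ and rational in $x$ with poles in $\Delta$.
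\end{enumerate}
\end{theorem}

The hypothesis holds in the standard setup of topological recursion, and it allows zeros of $dx$ of any order. Nothing is assumed about the periods of $y\,dx$ or about the other singularities of the curve. For $\cg=0$ the sum over $k$ in \eqref{eq:Z} is absent, and we obtain the following.

\begin{corollary}\label{cor:zero}
Let $x,y$ be rational functions on $\PP^1$, with $dy$ regular and non-zero on $\cP$. At any given points outside $\cP$, the value and all Taylor coefficients of $\omega_n^{\mathsf{tr}}=\sum_g\hbar^{2g-2+n}\omega_n^{(g)}$ are Borel summable in almost every direction.
\end{corollary}

\section{Proofs}\label{sec:proofs}

\subsection{Proof of the classification}

\begin{lemma}\label{lem:tri}
For a solution of the loop equations, $\omega_n-\delta_{n,2}B$ is holomorphic at $\hbar=0$. If two solutions agree modulo $\hbar^m$, the coefficient of $\hbar^m$ in their difference is holomorphic.
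\end{lemma}

\begin{proof}
The differential $\cW_n$ is $dx/(u\hbar)$ times a power series in $u\hbar$ and in the terms $u^{2k+1}\hbar^{2k}\partial_x^{2k}y$, $k\ge1$. Its coefficients are differential polynomials in the $\omega$'s. So $[u^0]\cW_n=\omega_{n+1}$, while $[u^r]\cW_n$ carries an explicit factor $\hbar$ for $r\ge1$. Both claims follow from \eqref{eq:loop} and symmetry.
\end{proof}

\begin{lemma}\label{lem:rigid}
An $\hbar$-independent KP integrable system with all $\omega_n-\delta_{n,2}B$ holomorphic is a Krichever system. A holomorphic first order deformation of a Krichever system that preserves \eqref{eq:det} and \eqref{eq:chain} comes from a variation of $(w,\mu)$.
\end{lemma}

\begin{proof}
We first work over either $\C$ or $\C[\epsilon]/(\epsilon^2)$. Choose a coordinate $z$ at a point $o$, and let $\sH$ and $\sH_+$ be the Laurent series and the Taylor series in $z$. Let $\cO_o$ be the ring of meromorphic functions on $\Sigma$ with poles only at $o$. Expand, for $|z'|<|z|$,
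\[
K(z,z')=\sum_{j\ge0}\psi_j(z)z'^j,\qquad -K(z',z)=\sum_{j\ge0}\psi_j^*(z)z'^j .
\]
Both $\psi_j$ and $\psi_j^*$ lie in $z^{-j-1}+\sH_+$. So their spans $\mathsf W$ and $\mathsf W^*$ are complements of $\sH_+$.

By \eqref{eq:chain} for $n=1$, each $\psi_i\psi_j^*\,dz$ is the expansion of a meromorphic differential on $\Sigma$ with a pole only at $o$. By the residue theorem, $\cO_o\mathsf W$ annihilates $\mathsf W^*$ under the residue pairing. The annihilator of $\mathsf W^*$ contains $\mathsf W$ and meets $\sH_+$ trivially, so it equals $\mathsf W$. Hence $\mathsf W$ is an $\cO_o$-module.

Over $\C$, the space $\mathsf W\psi_0^*dz$ is a non-zero submodule of the differentials on $\Sigma\setminus o$. So it consists of the differentials vanishing on some effective divisor. Thus $\mathsf W$ is the space of sections over $\Sigma\setminus o$ of a line bundle, written in a formal trivialization at $o$. The equality $\sH=\mathsf W\oplus\sH_+$ says that this bundle has no cohomology. By Section~\ref{sec:Szego}, $\mathsf W=h\mathsf W_S$, where $\mathsf W_S$ is the space of some Szeg\H o kernel $S$ and $h\in1+z\sH_+$.

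The coefficients of $K(z,z')-h(z)S(z,z')/h(z')$ in $z'$ lie in $\mathsf W\cap\sH_+=0$. Therefore $\omega_n=\omega_n^\Kr$ for $n\ge2$. The difference $\omega_1-\omega_1^\Kr$ is holomorphic, and we absorb it into $\mu$.

A first order deformation of $S$ is determined by a linear map $\mathsf W_S\to\sH/\mathsf W_S$, which is $\cO_o$-linear by the above. Since $\mathsf W_S$ is projective of rank one, this map lifts to multiplication by some $h\in\sH$. If $h\in\cO_o$, the kernel does not change. If $h\in\sH_+$, it changes by $(h(z)-h(z'))S$, which does not affect $\omega_n$ for $n\ge2$. Now $\dim\sH/(\cO_o+\sH_+)=\cg$, and the variation of $\omega_1$ is holomorphic. So the deformations form a space of dimension at most $2\cg$. The variations of $(w,\mu)$ give $2\cg$ independent ones, because they change the multipliers \eqref{eq:mult}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
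Sufficiency is Theorem~\ref{thm:source}. Let $\{\omega_n\}$ be a KP integrable solution. By the two lemmas it agrees modulo $\hbar$ with some $\{\omega_n^\np(w,\mu)\}$.

Suppose they agree modulo $\hbar^m$, $m\geq1$, and let $\dot\omega_n$ be the coefficient of $\hbar^m$ in the difference. It is holomorphic by Lemma~\ref{lem:tri}. Subtracting the identities \eqref{eq:det} and \eqref{eq:chain} for the two systems shows that $\dot\omega_n$ satisfies their linearizations at the Krichever system. By Lemma~\ref{lem:rigid} it comes from a variation $(\dot w,\dot\mu)$. After we add $\hbar^m(\dot w,\dot\mu)$ to $(w,\mu)$, the systems agree modulo $\hbar^{m+1}$. Induction gives existence. Uniqueness holds because the system determines its kernel, and the kernel determines \eqref{eq:mult}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:theta}]
The derivation of the loop equations in \cite[Section 4.2]{NP} uses no property of $\Theta$, so it applies to $\Xi$. Normalize $\Xi|_{v=0}=1$. If $\Xi$ and $\Xi'$ first differ at order $\hbar^m$, their systems differ at that order by $\prod_i(\eta(z_i)\partial_v)[\hbar^m]\log(\Xi/\Xi')|_{v=0}$. This is non-zero for some $n$. So the system determines $\Xi$, and Theorem~\ref{thm:A} applies.
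\end{proof}

\subsection{Parametrices}
From now on we are in the setting of Theorem~\ref{thm:B}. Put $\Pi=\Delta\cup x(O)$ and $X=\PP^1\setminus\Pi$. Points of $\PP^1$ are denoted by $p$, and the points above them by $i,j$.

Over $X$ the bundle $\cL=L\otimes x^*K_{\PP^1}^{-1/2}$ is flat: it is $\mathcal N$ twisted by the sign of $\sqrt{dx}$. We take norms in it from a Hermitian metric on $\mathcal N$ over $\Sigma$. Let $V=x_*\cL$, so that $V_p=\bigoplus_{x(i)=p}\cL_i$.

Since $x_*L$ has no cohomology, it is isomorphic to $\C^\sd\otimes K_{\PP^1}^{1/2}$. An isomorphism gives a holomorphic frame $\Phi_0\colon\C^\sd\to V$, and
\begin{equation}\label{eq:SPhi}
S(i,j)=\bigl[\Phi_0(p)\Phi_0(p')^{-1}\bigr]_{ij}\frac{\sqrt{dp}\sqrt{dp'}}{p-p'},
\end{equation}
because both sides are sections of $L$ in $i$ with the same pole.

Near $b\in\Pi$, with local coordinate $\zeta$, the frame $\Phi_0$ is a block diagonal matrix times a holomorphic invertible matrix $H$. There is one block for each point above $b$, and its columns form a local basis of the direct image of the half-differentials at that point. If the ramification index is $r$, we can take $\zeta=\chi^r$ and the block $\bigl(\chi(i)^k\sqrt{d\chi/d\zeta}\bigr)$, $0\le k<r$. Its $k$-th column has size $|\zeta|^{\alpha_k}$, where
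\[
\alpha_k=\frac{2k+1-r}{2r}\in\Bigl(-\frac12,\frac12\Bigr).
\]
The inverse block has entries $\chi(j)^{r-1-k}\sqrt{d\chi/d\zeta}$. So the rows of $\Phi_0\sqrt{dp}$ and the columns of $\Phi_0^{-1}\sqrt{dp}$ are holomorphic on $\Sigma$ near the points above $b$, where $p$ is replaced by $\zeta$ if $b=\infty$.

At a key point $q$ we choose the block differently. Let $\zeta=p-x(q)$, and let $r\ge2$ be the ramification index. Consider the function $F=py-\int_qx\,dy$ near $q$. Its critical points are the $r$ nearby points $i\in x^{-1}(p)$. Its critical values are $\phi(i)$, where $d\phi=y\,dx$. Since $dy(q)\ne0$, it is a deformation of the singularity $A_r$. By versality \cite{AGV}, in a suitable coordinate $\chi$ depending holomorphically on $\zeta$,
\[
F=-\frac{\chi^{r+1}}{r+1}+\sum_{k=0}^{r-1}a_k(\zeta)\chi^k,\qquad a_k(0)=0\ \ (k\ge1),\qquad a_1'(0)\neq0 .
\]
For $0\le k<r$ and $\hbar\in\DD_{\theta,0}$ put
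\[
I^0_{ik}=\frac{\chi(i)^k}{\sqrt{-F_{\chi\chi}(i)}},\qquad I_{ik}=\frac1{\sqrt{2\pi\hbar}}\int e^{(F-\phi(i))/\hbar}\chi^k\,d\chi .
\]
The integral is over the thimble through $i$ on which $\phi(i)-F\in e^{\ii\theta}\R_{\ge0}$, oriented so that $I^0$ is the leading term of $I$.

On the critical locus $F_{\chi\chi}d\chi=-F_{\chi\zeta}d\zeta$, and $F_{\chi\zeta}$ is a unit. So $I^0$ can serve as the block of $\Phi_0$ at $q$. Integration by parts shows that $\mathcal I=(e^{\phi(i)/\hbar}I_{ik})$ satisfies
\begin{equation}\label{eq:GM}
\hbar\,\partial_\zeta\mathcal I=\mathcal I\cdot(\text{a matrix holomorphic in $\zeta$ and polynomial in $\hbar$}).
\end{equation}

Fix small discs $D_b$ centred at the points $b\in x(\cP)$, whose closures are disjoint and contain no other point of $\Pi$. Let $P=P_\theta$ be the automorphism of $V$ equal to $I(I^0)^{-1}$ on the blocks of the key points inside these discs, and to $1$ on the other blocks and outside the discs. Put $\Phi=P\Phi_0$.

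The $r$ critical values are close to the vertices of a regular polygon of size $|\zeta|^{(r+1)/r}$. So they are distinct, and no three are collinear. The conditions $\phi(i)-\phi(j)\in e^{\ii\theta}\R_{>0}$ define finitely many arcs from $b$ to $\partial D_b$. We call them the \emph{initial arcs}, of type $(i,j)$. Initial arcs of types $(i,j)$ and $(j,k)$ do not meet in $X$. By the Picard--Lefschetz formula, across an initial arc
\begin{equation}\label{eq:PL}
P_+=\exp\bigl(\mathsf c\,e^{-(\phi(i)-\phi(j))/\hbar}\bigr)P_- .
\end{equation}
Here $\mathsf c\colon\cL_j\to\cL_i$ is flat, and is a bounded integer in the local frames. Where arcs overlap, the exponents add.

\begin{lemma}\label{lem:local}
\begin{enumerate}
\item Near each $b\in\Pi$ we have $\Phi=U\diag(\rho_k^{\alpha_k})H$, with $U^{\pm1}$ bounded uniformly in $\hbar\in\DD_{\theta,0}$. Here $\rho_k=|\zeta|+|\hbar|^{r/(r+1)}$ on the block of a key point, and $\rho_k=|\zeta|$ on the other blocks.
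\item On compact subsets of $X$ we have $P=1+O(1/R)$ for $\hbar\in\DD_{\theta,R}$. In the sector $|\arg\hbar-\theta|\le\pi/6$ the matrix $P_\theta$ has a uniform asymptotic expansion $\hat P=1+O(\hbar)$ independent of $\theta$. The difference $P_\theta-P_{\theta'}$ is exponentially small where two such sectors overlap.
\end{enumerate}
\end{lemma}

\begin{proof}
Rotating the thimbles from the direction $\theta$ to the direction $\arg\hbar$ multiplies $I$ by a bounded number of factors as in \eqref{eq:PL}. In each of them $Z=\phi(i)-\phi(j)$ has argument between $\theta$ and $\arg\hbar$, so
\[
|e^{-Z/\hbar}|\le\exp\bigl(-|Z|\Re(e^{\ii\theta}/\hbar)\bigr)\le1 .
\]
For the rotated thimbles the steepest descent method applies uniformly in any compact family of Morse polynomials with distinct critical values. This remains true when a thimble passes close to another critical point, since $d\chi/dF$ has only inverse square root singularities. This proves (2).

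For (1) only the key blocks need attention. Rescale $\chi$ by $\rho^{1/r}$ and $\hbar$ by $\rho^{(r+1)/r}$. This extracts the factor $\rho^{\alpha_k}$ from $I_{ik}$, and the rescaled $a_1,\dots,a_{r-1}$ are bounded.

If $|\hbar|^{r/(r+1)}\ge|\zeta|$, the rescaled $\hbar$ has size comparable to $1$. Replacing the thimble by two rays on which $\chi^{r+1}/\hbar>0$ shows that the rescaled integral is bounded. Otherwise the rescaled $a_1$ has size comparable to $1$, and the rescaled $a_2,\dots,a_{r-1}$ are small. Then the previous paragraph gives the bound. So $U$ is bounded.

The factors \eqref{eq:PL} are unipotent, so the determinant of $I(I^0)^{-1}$ does not depend on $\theta$ and is holomorphic in $\hbar\in\C^*$. It is bounded, since $\sum_k\alpha_k=0$ and $|\det I^0|=1$. It tends to $1$ as $\hbar\to0$, so it equals $1$. Hence $U^{-1}$ is bounded too.
\end{proof}

\subsection{A formal Riemann--Hilbert problem}
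By the stationary phase formula, the coefficients of $\Phi_0^{-1}\hat P\Phi_0$ are meromorphic in $D_b$. Let $\hat k=\hat Y(p)\hat Y(p')^{-1}/(p-p')$ be the formal kernel for the jump $\Phi_0^{-1}\hat P^{-1}\Phi_0$ on the positively oriented circles $\partial D_b$. It is given by the Neumann series. The matrix $\hat\Psi=\hat P\Phi_0\hat Y$ has no jump on the circles.

\begin{proposition}\label{prop:formal}
For $x(i)=p$ and $x(j)=p'$ we have
\[
K^\np(i,j)=\bigl[\hat\Psi(p)\hat\Psi(p')^{-1}\bigr]_{ij}\frac{\sqrt{dp}\sqrt{dp'}}{p-p'} .
\]
\end{proposition}

\begin{proof}
Denote the right hand side by $\hat K$. Let $i$ and $j$ be near points that lie above $\Pi$ and are not key points. Then $\hat P$ is the identity on their blocks, and by \eqref{eq:SPhi}
\begin{equation}\label{eq:KminusS}
\hat K-S=\Bigl[\Phi_0(p)\Bigl(\hat k-\frac1{p-p'}\Bigr)\Phi_0(p')^{-1}\Bigr]_{ij}\sqrt{dp}\sqrt{dp'} .
\end{equation}
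This is holomorphic. The same local forms show that $\hat K-S$ is holomorphic when one or both points lie above $X$. So $\hat K$ defines a KP integrable system, with poles only at $\cP$.

We check the loop equations at $q\in\cP$. Since $y-y(q)$ is a local coordinate, \eqref{eq:loop} holds if and only if the product of that expression with each power of $y$ has no residue. After integration by parts this becomes
\[
\res_{z=q}e^{uy}\,\cW_n(z,u;z_{\set n})=0,
\]
as a series in $u$. Sum $e^{uy}\cW_n$ over the $r$ points near $q$ with $x(z)=p$, and put $p^\pm=p\pm u\hbar/2$. By \eqref{eq:chain} the sum is linear in the entries of $\hat{\mathcal I}(p^-)^{-1}\hat{\mathcal I}(p^+)$, where $\hat{\mathcal I}$ is the expansion of $\mathcal I$. For generic $z_{\set n}$ the coefficients are holomorphic in $p^\pm$, apart from a factor $1/(u\hbar)$ when $n=0$. By \eqref{eq:GM}, these entries are series in $u$ and $\hbar$ with coefficients holomorphic at $p=x(q)$. So the residue vanishes.

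By Theorem~\ref{thm:A}, $\hat K$ is the non-perturbative kernel for some parameters. Its multipliers are those of $S$, so the parameters are $(w,\mu)$.
\end{proof}

An \emph{observable} is a polynomial $f$ in $\hbar$ and in the Taylor coefficients of $k-\frac1{p-p'}$ at points of $\Pi^2$. We write $\hat f$ for its value on $\hat k$. By \eqref{eq:KminusS} and \eqref{eq:det}, every series in Theorem~\ref{thm:B}(1) is of this form.

\subsection{The spectral network}
A \emph{charge} at $(i,j)\in\Sigma_2$ is a germ of $Z=\int_j^iy\,dx$, for some path of integration. It is a primitive of $\varpi$.

Cover $\Sigma_2$ by finitely many closed coordinate discs $|v|\le1$, called \emph{charts}, such that the discs $|v|<1/2$ still cover and only the centres can lie above $\Pi$. Fix a primitive $h$ of $\varpi$ on each chart. If $\varpi$ is holomorphic there, we choose $v$ so that $h$ is zero or a multiple of a positive power of $v$. At a pole we use the principal branch of $\log v$. On a chart every charge has the form
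\begin{equation}\label{eq:charge}
Z=h(v)+\varrho ,
\end{equation}
where $\varrho$ lies in one coset of the group of periods of $y\,dx$. These cosets generate a finitely generated group $\Lambda\subset\C$. Fix a word norm $\|\cdot\|$ on it.

We call $\theta$ \emph{Diophantine} if
\begin{equation}\label{eq:dioph}
|\Im(e^{-\ii\theta}\varrho)|\ge c\,|\varrho|\,\|\varrho\|^{-C}\qquad\text{for all }\varrho\in\Lambda\setminus0 .
\end{equation}
By the Borel--Cantelli lemma almost every $\theta$ is Diophantine. Fix such a direction; constants may now depend on it.

The ray $e^{\ii\theta}\R_{>0}$ does not meet $\Lambda$. So a charge with value on this ray is not constant. Its trajectory $Z=e^{\ii\theta}t$ can be followed for all larger $t$ and stays above $X$. Indeed, it cannot reach the centre of a chart where $\varpi$ is holomorphic, and it cannot reach a pole in finite time.

A \emph{wall} is such a trajectory, starting at some $t=m\geq0$, together with a flat map $\mathsf c\colon\cL_j\to\cL_i$ along it. Its matrix is $A=\mathsf c\,e^{-Z/\hbar}\in\operatorname{End}V$. A \emph{passage} is a wall together with a value $t>m$, called the \emph{mass}. We draw walls in $X$. Across an oriented piece of a finite collection of walls, the \emph{jump} is
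\[
J=\exp\sum\pm A .
\]
The sum is over the passages through the point, and the signs compare orientations.

The \emph{primary} walls are the continuations of the initial arcs. They have $m=0$, and $\mathsf c$ is as in \eqref{eq:PL}. The other walls are produced as follows.

A \emph{word} at $p\in X$ is a sequence of passages through $p$ of types $(i_0,i_1),\dots,(i_{k-1},i_k)$. The sum of their charges is a charge at $(i_0,i_k)$ with value on the ray. So it generates a trajectory leaving $p$, whose initial mass is the sum of the masses. In particular $i_0\ne i_k$. The same holds for subwords, so $k<\sd$.

For $k\ge2$ we put on this trajectory the matrix $\kappa A_1\cdots A_k$. The numbers $\kappa$ are fixed by requiring that the ordered product of the jumps around $p$ equal $1$, in the algebra with basis $1$ and the words. The coefficient of a single passage in this product is zero, because its incoming and outgoing halves cancel. The coefficient of a longer word is its own $\kappa$ plus a polynomial in the $\kappa$'s of its proper subwords. So there is a unique solution, and $\kappa$ depends only on the word.

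The number $\kappa$ is rational and is determined by the cyclic order, with coincidences, of a bounded number of analytic half-curves. Hence it takes finitely many values. If all passages of the word run along the same curve germ, then $\kappa=0$, since the product of the jumps is already $1$.

The \emph{network} is the smallest collection of walls that contains the primary walls and the wall of each of its words with $k\ge2$ and $\kappa\ne0$. Its \emph{truncation} at $M$ consists of the parts with $t\le M$. We shall see that it is finite. By construction,
\begin{equation}\label{eq:flat}
\text{the product of its jumps around any $p\in X$ is }1+(\text{words of mass}\ge M).
\end{equation}

\begin{lemma}\label{lem:arcs}
There is $\ell>0$ such that pieces of trajectories of $t$-length at most $\ell$, called \emph{short arcs}, have the following properties. Each lies in a chart, and $\arg v$ varies along it by at most $\pi$. Its image in $\PP^1$ is $C$-regular for the spherical metric, and it passes through any point at most $C$ times. For two short arcs, the set of pairs of parameters with the same image has at most $C$ isolated points.
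\end{lemma}

\begin{proof}
Crossing an annulus $1/2\le|v|\le1$ takes a time bounded below, so a short arc stays in a chart. If $h$ is a monomial, $\arg v$ varies by less than $\pi$, because $h$ moves along a line. At a pole $|\varpi|\ge c|dv/v|$, so the variation is at most $\ell/c$.

Thus a short arc is a piece of a smooth level set of $\Im(e^{-\ii\theta}h)$ on the sector $0<|v|\le1$, $|\arg v|\le2\pi$, of the universal cover. These level sets form finitely many definable families, which gives the two counting statements. It also shows that the arc splits into boundedly many pieces on which the real and imaginary parts of $x$, or of $1/x$, are monotone. This gives regularity.
\end{proof}

\begin{proposition}\label{prop:count}
\begin{enumerate}
\item There are at most $e^{C(1+t)}$ walls with initial mass at most $t$.
\item For a passage of mass $t$ we have $|\mathsf c|\le e^{C(1+t)}$, and $\|\varrho\|\le C(1+t)$ in \eqref{eq:charge}.
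\item Fix $m_1>0$. A passage of mass $t\ge m_1$ is at distance at least $e^{-C(1+t)}$ from $\Pi$, and at least $c(1+t)^{-C}$ from $\Pi\setminus\Delta$.
\end{enumerate}
\end{proposition}

\begin{proof}
A passage has a rooted planar tree of ancestors. The root edge is the part of its wall before the passage. At the start of this edge we attach the trees of the letters of the word that produced the wall. The leaf edges are initial parts of primary walls, and the total $t$-length of the tree is the mass $t$.

\emph{Step 1: the tree has at most $C(1+t)$ edges.} For a small $m_0$, call the part $t\le m_0$ of a primary wall its \emph{core}. We choose $m_0$ so that the cores lie in the discs of half the radius of $D_b$, and no concatenation of trajectories of total length $m_0$ joins such a disc to $\partial D_b$.

Two consecutive letters of a word cannot both lie on cores. So, if the tree has more than one edge and we delete the leaf edges of length at most $m_0$, every inner vertex keeps a child. The reduced tree has at most $t/m_0$ leaves. It is therefore a union of at most $2t/m_0$ chains whose inner vertices are bivalent. It suffices to bound the number of bivalent vertices on a stretch of a chain of length $m_0$.

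These vertices lie on cores, so the stretch stays in one disc $D_b$. Along it the points $i$ and $j$ move continuously, except that at a vertex they may jump between sheets near one key point. So each of them stays in one component of $x^{-1}(D_b)$. Let $\phi$ denote primitives of $y\,dx$ on these components. By the form of the charges in \eqref{eq:PL},
\[
Z-\phi(i)+\phi(j)\quad\text{is constant along the stretch.}
\]

Only boundedly many branches of $\phi$ occur here. Indeed, suppose the component of $j$, say, contains a pole of $y\,dx$. Then $j$ never jumps, and $i$ is near a key point. As $D_b$ is small, $|y(j)\,dx|\le2|\varpi|$, so $j$ winds around the pole by a bounded angle.

At each vertex $\kappa\ne0$, so the incoming edge meets some core at an isolated point. This point is an isolated solution, on that core, of the equation $\Im e^{-\ii\theta}(\phi(i)-\phi(j))=\mathrm{const}$, for one of boundedly many branches. The left hand side is a definable function on the core, so the number of such solutions is bounded. A solution, with its branch, determines $Z$. The mass increases strictly along the stretch, so no solution is used twice. This completes Step 1.

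\emph{Step 2: counting.} Consider a wall with initial mass at most $t$ whose tree has $n\le C(1+t)$ edges. There are at most $C^n$ choices for the planar tree and the primary walls at its leaves. There are at most $2^{n+t/\ell}$ choices for the integer parts of the lengths of the non-root edges divided by $\ell$.

Given these choices, we rebuild the wall starting from the leaves. At each inner vertex every letter is confined to a known short arc, and two of the letters have different curve germs. By Lemma~\ref{lem:arcs} there are at most $C$ possibilities for the word. This proves (1).

The tree of a passage consists of at most $C(1+t)$ short arcs. Parallel transport along a short arc has bounded norm, and the numbers $\kappa$ are bounded. This bounds $\mathsf c$. Along a short arc or under a change of chart, $\varrho$ changes by an element of a fixed finite set. Under addition of charges it is additive up to such an element. Indeed, these corrections are definable functions with values in $\Lambda$. This proves (2).

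\emph{Step 3: distances.} Suppose the passage lies in a chart centred above $b\in\Pi$, so that $h(v)=e^{\ii\theta}t-\varrho$. If $\varpi$ has a pole there, then $b\in\Delta$, and $|h(v)|\le C(1+t)$ gives $|v|\ge e^{-C(1+t)}$. Otherwise $|h(v)|\le C|v|$. Then either $|h(v)|\ge m_1/2$, or $|\varrho|\ge m_1/2$ and \eqref{eq:dioph} gives $|h(v)|\ge c(1+t)^{-C}$. The distance to $b$ is comparable to a power of $|v|$, so (3) follows.
\end{proof}

\subsection{A bound that is uniform in the cutoff}
Let $M$ be an integer larger than the masses on the initial arcs, and let $J$ be the jump of the network truncated at $M$. Let $\Gamma_M$ be the union of the circles $\partial D_b$ and of the truncated walls with their initial arcs removed. It is a compact subset of $X$. Consider the jump
\[
\mathsf J=\Phi_+^{-1}J\,\Phi_- .
\]
By \eqref{eq:PL} it equals $1$ off $\Gamma_M$.

\begin{proposition}\label{prop:bound}
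There is $R$ such that for all $M$ this jump has a kernel $k_{\theta,M}$, holomorphic in $\hbar\in\DD_{\theta,R}$. The value $f_{\theta,M}$ of an observable $f$ on this kernel is bounded on some disc $\DD_{\theta,R_f}$, uniformly in $M$. If $f$ involves only points of $\Pi\setminus\Delta$, one can take $R_f=R$.
\end{proposition}

\begin{proof}
Cut all walls, with the initial arcs removed, into short arcs $\gamma$ of length $\ell$, with starting masses $t_\gamma$. These masses are at least some $m_1>0$, because every word of length two or more has a letter outside the cores. We also count the circles among the curves $\gamma$.

Write $\mathsf J=\Phi_-^{-1}(1+Q)\Phi_-$, so that $1+Q=\Phi_-\Phi_+^{-1}J$. On a wall $|e^{-Z/\hbar}|\le e^{-Rt}$ for all $\hbar\in\DD_{\theta,R}$. By Lemma~\ref{lem:local}(2) and Proposition~\ref{prop:count}, for large $R$ we have
\[
|Q|\le\sum_\gamma\epsilon_\gamma1_\gamma,\qquad \epsilon_\gamma=Ce^{(C-R)t_\gamma}\ \text{ for short arcs},\qquad\epsilon_\gamma=C/R\ \text{ for circles}.
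\]
Moreover $\sum_\gamma\epsilon_\gamma\to0$ as $R\to\infty$.

We claim that the operators
\begin{equation}\label{eq:op}
\Phi_-\,\cC_-\,\Phi_-^{-1}\colon L^2(\gamma')\to L^2(\gamma)
\end{equation}
are bounded uniformly in $\gamma$, $\gamma'$ and $\hbar$. They act on half-differentials, so we may use any M\"obius coordinate. Choose $\alpha<1/2$ with all $|\alpha_k|\le\alpha$. By Lemma~\ref{lem:local}(1), $|\Phi^{\pm1}|\le C\dist(\cdot,\Pi)^{-\alpha}$, and this function is uniformly square integrable on $C$-regular curves. So the part of the integral kernel away from the diagonal is Hilbert--Schmidt. Near the diagonal and away from $\Pi$, David's theorem applies directly.

Near a point of $\Pi$ we use Lemma~\ref{lem:local}(1). The bounded factors $U^{\pm1}$ can be dropped. Replacing $H(\zeta)H(\zeta')^{-1}$ by $1$ changes the operator by a Hilbert--Schmidt one. What remains is diagonal, with entries $(\rho/\rho')^{\alpha_k}/(\zeta-\zeta')$. Since $|\rho-\rho'|\le|\zeta-\zeta'|$, such an entry differs from the Cauchy kernel by at most
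\[
C\max(\rho,\rho')^{\alpha-1}\min(\rho,\rho')^{-\alpha}\le C\max(|\zeta|,|\zeta'|)^{\alpha-1}\min(|\zeta|,|\zeta'|)^{-\alpha}.
\]
On $C$-regular curves this kernel passes the Schur test with the function $|\zeta|^{-1/2}$, because $\alpha<1/2$. Together with David's theorem this proves the claim.

Now we solve, on $\Gamma_M$, the equation
\[
\psi(s)=\frac{\Phi_-(s)}{s-p'}+\bigl(\Phi_-\cC_-\Phi_-^{-1}Q\psi\bigr)(s)
\]
in the norm $\|\psi\|^2=\sum_\gamma\epsilon_\gamma\|\psi\|^2_{L^2(\gamma\cap\Gamma_M)}$. Split $Q=\sum Q_\gamma$ with $|Q_\gamma|\le\epsilon_\gamma1_\gamma$. By \eqref{eq:op} and the Cauchy--Schwarz inequality, the operator on the right has norm at most $C\sum\epsilon_\gamma$. This is less than $1/2$ for large $R$. The Neumann series then converges and gives the kernel
\[
k_{\theta,M}(p,p')=\frac1{p-p'}+\frac1{2\pi\ii}\int_{\Gamma_M}\frac{\Phi_-^{-1}Q\psi}{s-p}\,ds .
\]
Its Taylor coefficients at $(p,p')\in\Pi^2$ are bounded by a constant times the product of the norms of derivatives of $\Phi_-^{-1}/(s-p)$ and of $\Phi_-/(s-p')$. For a derivative of order $a$, the squared norm is at most
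\[
C_a\sum_\gamma\epsilon_\gamma\dist(\gamma,p)^{-2a-2}.
\]
By Proposition~\ref{prop:count} this sum converges once $R$ is large enough in terms of $a$. If $p\notin\Delta$, one value of $R$ serves for all $a$.
\end{proof}

\subsection{Comparison of nearby directions}

\begin{proposition}\label{prop:compare}
All but countably many Diophantine directions $\theta$ have the following property. For every large integer $M$ there are Diophantine directions $\theta_-<\theta<\theta_+$ within $\pi/6$ of $\theta$ such that, for every observable $f$,
\[
f_{\theta,M}-f_{\theta_\pm,M}=O\bigl(e^{-M/(2|\hbar|)}\bigr)\qquad\text{as }\hbar\to0,\ \arg\hbar=\theta .
\]
\end{proposition}

\begin{proof}
Fix $M$ and a Diophantine $\theta$. Choose an interval $\mathsf S$ with rational endpoints that contains $\theta$ and lies within $\pi/6$ of it. Let $\arg\hbar\in\mathsf S$, and put $\varepsilon=e^{-M/(2|\hbar|)}$. We show that, up to $O(\varepsilon)$, the kernel $k_{\theta,M}$ agrees near $\Pi^2$ with the kernel of a problem from a fixed countable list.

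Cut $\PP^1$ into cells along rational horizontal and vertical lines. We choose lines that avoid the vertices of the truncated network and contain no piece of a wall. First take a small rectangle around each finite point of $\Pi$ and the exterior of a large rectangle, all disjoint from $\Gamma_M$. These are the \emph{special} cells. Cut the rest into \emph{ordinary} rectangles, so small that the charge of each passage through such a cell satisfies $|Z-e^{\ii\theta}t|\le t/4$ on the whole cell. There
\[
\Re(Z/\hbar)\ge\bigl(\cos\tfrac\pi6-\tfrac14\bigr)\,t/|\hbar|\ge t/(2|\hbar|).
\]

Define a piecewise holomorphic automorphism $G$ of $V$ as follows. On special cells put $G=P$. The truncated network cuts an ordinary cell into finitely many faces. Join each face to a base face by a path in the cell, and let $G$ be the ordered product of the jumps along this path, each continued analytically to the cell. Then $G-1$ is exponentially small on the cell. Every loop in the cell is a product of conjugates of small loops around vertices. So by \eqref{eq:flat},
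\begin{equation}\label{eq:G}
G_+^{-1}JG_-=1+O(\varepsilon)
\end{equation}
on the walls, and this estimate persists under continuation to the whole cell. On special cells the left hand side is exactly $1$.

The matrix $\mathsf g=\Phi_0^{-1}G^{-1}\Phi$ equals $1$ on the special cells. By Section~\ref{sec:Cauchy}, for $p'$ near $\Pi$ the matrix $\mathsf gk_{\theta,M}$ is a kernel for the jump $\Phi_0^{-1}G_+^{-1}JG_-\Phi_0$. This jump is $1+O(\varepsilon)$, except on the sides of the ordinary cells.

On such a side $J=1$, and $G_+^{-1}G_-$ is piecewise analytic. Where the side crosses a wall, $G_+$ and $G_-$ are multiplied by the same jump, up to the error in \eqref{eq:G}. So $G_+^{-1}G_-=T+O(\varepsilon)$ on the side, where $T$ is the analytic continuation of one of its pieces. By Lemma~\ref{lem:local}(2), $T=1+O(\hbar)$. The small norm estimate now shows that $k_{\theta,M}$ agrees near $\Pi^2$, up to $O(\varepsilon)$, with the kernel for the jump $\Phi_0^{-1}T\Phi_0$ on the sides of the cells.

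The data consisting of $\mathsf S$, the cells and the matrices $T$ belong to a countable set independent of $\theta$. Indeed, each $T$ is a finite rational combination of terms $\mathsf c\,e^{-Z/\hbar}$, where $Z$ is a charge and $\mathsf c$ is a product of parallel transports and of the maps in \eqref{eq:PL}. Next to a special cell it may be multiplied by a branch of $P^{\pm1}$, which is specified by integral homology classes of contours.

Choose such data for each Diophantine $\theta$. This splits the Diophantine directions into countably many classes. A subset of the line has at most countably many points that are isolated from the left or from the right. Discard these points from each class, for each $M$. A remaining $\theta$ has directions $\theta_\pm$ of its own class on both sides, and they have the required property.
\end{proof}

\subsection{Proof of the summability}
Let $\theta$ be as in Proposition~\ref{prop:compare}. After a rotation we may write $\theta=0$. Fix an observable $f$.

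For $\vartheta\in\{0,\theta_\pm\}$, Proposition~\ref{prop:bound} shows that $\hbar f_{\vartheta,M}$ lies in the Hardy space $H^2$ of a half-plane in the variable $1/\hbar$. By the Paley--Wiener theorem,
\begin{equation}\label{eq:PW}
\hbar f_{\vartheta,M}=\int_0^{e^{\ii\vartheta}\infty}e^{-\xi/\hbar}g_{\vartheta,M}(\xi)\,d\xi,\qquad\|e^{-R_f\xi}g_{0,M}\|_{L^2(0,\infty)}\le C,
\end{equation}
with $C$ independent of $M$. We show that $g_{0,M}$ is the continuation of $\cB\hat f$ to $[0,M/2)$. We use the identity
\begin{equation}\label{eq:CL}
\int\frac{g(\xi)\,d\xi}{\xi-\sigma}=\int_0^\infty e^{s\sigma}\Bigl(\int e^{-s\xi}g(\xi)\,d\xi\Bigr)ds,\qquad\Re\sigma<0,
\end{equation}
which holds for an integrable $g$ on a segment in $\Re\xi\ge0$.

\subsubsection{Near the origin}
For an arbitrary direction $\vartheta$, let $f_\vartheta$ be the value of $f$ on the kernel for the jump $\Phi_0^{-1}P_\vartheta^{-1}\Phi_0$ on the circles alone. By Lemma~\ref{lem:local}(2) and the small norm estimate, $f_\vartheta$ has the expansion $\hat f$ in the sector $|\arg\hbar-\vartheta|\le\pi/6$. For the same reason, $f_\vartheta-f_{\vartheta'}$ and $f_{0,M}-f_0$ are exponentially small.

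By the Ramis--Sibuya theorem, $\cB\hat f$ converges near $0$. Moreover, for small $\delta$ the Laplace transform of $(g_{0,M}-\cB\hat f)1_{[0,\delta]}$ decays exponentially. By \eqref{eq:CL} its Cauchy integral extends holomorphically to a neighbourhood of $0$. A density is the jump of its Cauchy integral, so $g_{0,M}=\cB\hat f$ near $0$.

\subsubsection{Along the ray}
Let $\mathcal G_\vartheta$ be the Cauchy integral of $g_{\vartheta,M}$ over $[0,Me^{\ii\vartheta}]$. For real $s=1/\hbar\to\infty$, cutting the integral \eqref{eq:PW} at this point changes it by $O(e^{-Ms/2})$. By Proposition~\ref{prop:compare} and \eqref{eq:CL}, the differences $\mathcal G_0-\mathcal G_{\theta_\pm}$ extend from the left half-plane to $\Re\sigma<M/2$.

The function $\mathcal G_{\theta_+}$ is holomorphic in the lower half-plane and near $(0,M/2)$. Hence $\mathcal G_0$ continues analytically across $(0,M/2)$ from below. Using $\theta_-$, it also continues from above. So its jump $g_{0,M}$ is analytic on $(0,M/2)$.

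Since $M$ is arbitrary, $\cB\hat f$ continues along the whole ray. By \eqref{eq:PW}, $e^{-R_f\xi}\cB\hat f$ is square integrable. Thus $\hat f$ is Borel summable on $\DD_{0,R_f}$. The same bound shows that
\[
s_\theta\hat f=\lim_{M\to\infty}f_{\theta,M}.
\]
So summation of observables respects sums and products. This proves part (1) of Theorem~\ref{thm:B}, and with it Corollary~\ref{cor:zero}.

\subsubsection{The summed tau function}
Let $p_0=x(o)\notin\Delta$. By Proposition~\ref{prop:bound}, all observables at $(p_0,p_0)$ are summable on one disc. So for each $\hbar$ in this disc, $s_\theta\tau_{o,z}^\np$ is defined and satisfies the Hirota equations.

Put $\mathbf y=\diag(y(i))$ and
\[
\hat T(p)=\hat\Psi(p)\hat\Psi(p_0)^{-1},\qquad\hat{\mathsf L}=\hat T^{-1}(\hbar\partial_p+\mathbf y)\hat T .
\]
The Taylor coefficients of $\hat T$ and $\hat{\mathsf L}$ at $p_0$ are observables. The coefficients of $\hat{\mathsf L}$ in $\hbar$ are single-valued and holomorphic off $\Delta$.

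Near a point of $\Delta$, the matrix $\hat T$ is a block diagonal matrix times an invertible series with holomorphic coefficients. The blocks of the key points contribute no pole to $\hat{\mathsf L}$, by \eqref{eq:GM}. The other blocks do not depend on $\hbar$ and contribute poles of bounded order. So $\hat{\mathsf L}$ is a polynomial in $p$ of bounded degree, whose coefficients are observables, divided by a fixed polynomial with zeros in $\Delta$.

Its sum $\mathsf L$ is therefore rational in $p$ and holomorphic in $\hbar$. The summed Taylor series $T$ satisfies $\hbar T'+\mathbf yT=T\mathsf L$. This is a linear equation with coefficients analytic at $p_0$, so $T$ converges. The matrix $\Psi=\exp\bigl(\frac1\hbar\int_{p_0}^p\mathbf y\,dp\bigr)T$ then satisfies \eqref{eq:Lax}, by Proposition~\ref{prop:formal}. This completes the proof of Theorem~\ref{thm:B}. \qed

\section{Back to the Borot--Eynard proposal}

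Borot and Eynard \cite{BE} deduced from their conjecture a Lax system with coefficients that are formal in $\hbar$. Formal quantum curves were constructed under admissibility assumptions in \cite{EGMO}. Theorem~\ref{thm:B} gives an analytic version. For fixed $(w,\mu)$ there is a rational linear system, holomorphic in $\hbar$ on a disc, whose KP tau function has the non-perturbative series as its coefficientwise asymptotic expansion. This tau function is recovered from the series by Borel summation.

Summability cannot be replaced by convergence, and it cannot hold in every direction. For the Airy curve $x=z^2$, $y=z$, the coefficient of $\omega_1^{(g)}$ is $(6g-3)!!/(24^gg!)$ up to an exponential factor. So the Borel transform has a finite radius of convergence.

Theorem~\ref{thm:A} has the full generality of \cite{NP}, but Theorem~\ref{thm:B} does not. We have not treated key points at which $dy$ has a zero or a pole, since they need other local models. Nor have we treated multivalued $x$ or $y$, as for mirror curves and $A$-polynomials, where the walls have infinitely many types. Finally, $w$ and $\mu$ are constants in Theorem~\ref{thm:B}. We make no claim about the trans-series obtained by substituting values of order $1/\hbar$ for them, as is done in \cite{EM}.

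\end{document}
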